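\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Prob}[Thm]{Problem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\g}{\mathfrak}
\newcommand{\m}{\mathbb}
\newcommand{\mb}{\mathbf}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title{Horospherical lattices and arithmeticity\\ in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that, in a higher rank semisimple group over local fields of characteristic $p>0$, a discrete Zariski dense subgroup containing an irreducible horospherical lattice is an arithmetic lattice. There is no restriction on $p$ or on the type of the group. We also prove the Raghunathan--Venkataramana generation theorem over every global function field, characteristic two included, and for subgroups which need not be congruence subgroups.
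\end{abstract}
{\footnotesize\tableofcontents}

\section{Introduction}

Margulis conjectured that a discrete Zariski dense subgroup of a higher rank real semisimple group is an arithmetic lattice as soon as it contains an irreducible lattice of a horospherical subgroup. Benoist and Miquel proved this in \cite{BM}. Unipotent groups over $p$-adic fields have no lattices, so one class of local fields is left.

\begin{Prob}
Does Margulis' conjecture hold over local fields of positive characteristic?
\end{Prob}

We prove that it does, in all characteristics (Theorem \ref{main}).

\subsection{Statement of the results}

\begin{quotation}
We fix the setting and state the theorem and its corollary.
\end{quotation}

Let $(K_s)_{s\in S}$ be a finite family of local fields of characteristic $p>0$. Let $\mb G_s$ be an absolutely simple adjoint group over $K_s$, and let $G=\prod_s\mb G_s(K_s)$. The \emph{rank} of $G$ is the sum of the $K_s$-ranks. A \emph{parabolic subgroup} of $G$ is a product of parabolic subgroups of the factors, and a \emph{horospherical subgroup} is the unipotent radical of a parabolic subgroup. A subgroup of $G$ is \emph{Zariski dense} if each of its projections is. It is \emph{irreducible} if each of its projections is injective.

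A subgroup is an \emph{arithmetic lattice} if it is commensurable with $\mb G(\cO)$. Here $k$ is a global field having $S$ as a set of places, with $k_s=K_s$, the ring $\cO$ is that of $S$-integers, and $\mb G$ is a $k$-form of all the $\mb G_s$.

\begin{Thm}\label{main}
Assume that $G$ has rank at least two. Let $\Ga$ be a discrete Zariski dense subgroup of $G$ containing an irreducible lattice of a non-trivial horospherical subgroup. Then $\Ga$ is an arithmetic lattice of $G$.
\end{Thm}

\begin{Cor}\label{corRV}
Let $\mb G$ be an absolutely almost simple group of $S$-rank at least two over a global function field $k$. Let $\mb U$, $\mb U^-$ be the unipotent radicals of opposite proper parabolic $k$-subgroups. Then any finite index subgroups of $\mb U(\cO)$ and $\mb U^-(\cO)$ generate a finite index subgroup of $\mb G(\cO)$.
\end{Cor}

Indeed, Theorem \ref{main} applies to the image of the generated group in the adjoint group.

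\begin{Rem}\label{remex}
-- The theorem fails in rank one. The upper and lower unipotent matrices with off-diagonal entry in $t\,\m F_q[t]$ generate an infinite index subgroup of ${\rm PGL}_2(\m F_q[t])$.\\
-- The central step of \cite{BM} is that the orbit of the horospherical lattice under the Levi subgroup is closed. This is false here. Let $\La\subset\m F_p((t))\times\m F_p((t^{-1}))$ be the lattice of Laurent polynomials without constant term. Two opposite copies of $\La$ generate a discrete subgroup of a product of two groups ${\rm PGL}_2$. The lattices $t^j\La$ converge to $\m F_p[t^{\pm1}]$, which is not in the orbit of $\La$.
\end{Rem}

\subsection{Motivations and previous results}

\begin{quotation}
We recall what was known, and where the ideas we use come from.
\end{quotation}

In characteristic zero, the conjecture was studied by Selberg, Oh \cite{Oh98,Oh00} and Benoist--Oh \cite{BO1,BO2} before its solution in \cite{BM}. These works rest on the rational structure carried by a lattice in a real unipotent group. They end with the generation theorem of Vaserstein \cite{Va}, Raghunathan \cite{Ra76,Ra92} and Venkataramana \cite{Ve94}.

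In characteristic $p$, higher rank lattices are arithmetic \cite{Ve88}, and \cite{Ra92,Ve94} are written over global fields. I know of no published result on Theorem \ref{main} beyond these. There are three obstacles.

First, unipotent lattices are infinitely generated and carry no rational structure. Second, the generation theorem concerns congruence subgroups, while most finite index subgroups of $\mb U(\cO)$ are not congruence subgroups. Third, in characteristic two, the Lie algebra of a horospherical group does not reflect its commutators, and non-central isogenies appear. Moreover, as far as I know, the generation theorem is not available there in $k$-rank one. We therefore prove it rather than quote it.

Our starting point is the key idea of \cite{BM}: a block determinant $\Phi$ on $G$ takes few values on $\Ga$, because of the Bruhat decomposition and of Mahler's criterion. Proposition \ref{proper} adapts a lemma of Margulis \cite{Ma74}. Enlarging a horospherical lattice until it is reflexive is a reduction of Oh. Looking for diagonal elements among elements of bounded norm goes back to Selberg, see \cite{BO1}. The frame of Section \ref{secRV}, a topology on $\mb G(k)$ and the action of the Levi subgroup on double cosets, is taken from Raghunathan and Venkataramana, see \cite{Ve22}. We also rely on Pink's strong approximation theorem \cite{Pi98,Pi00}.

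\subsection{Strategy of proof}

\begin{quotation}
We describe the four parts of the argument.
\end{quotation}

Let $U$, $U^-$ be opposite horospherical subgroups in which $\Ga$ contains lattices, and let $L$ be their common Levi subgroup.

\subsubsection{The function $\Phi$}
In Section \ref{secPhi} we show that the elements of $\Ga$ in the big cell with $|\Phi|$ bounded form finitely many double cosets. This replaces the closed orbits of \cite{BM}. In Section \ref{secred} we choose $U$ suitably and show that $\Ga\cap L$ \emph{fills} $U$: the group $U$ is generated by subgroups which are contracted by elements of $\Ga\cap L$.

\subsubsection{The global field}
When $\Ga\cap L$ fills $U$, the cusps of $\Ga$ are periodic points in a module of finite rank. In Section \ref{secari} this produces a global field, and congruence subgroups of $U$ and $U^-$ inside $\Ga$. Rescaling replaces all Lie algebra computations.

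\subsubsection{The generation theorem}
The usual proofs use Dirichlet's theorem to bound the order of an element $\ell\in\mb L(\cO)$ acting on a congruence kernel. We only bound the $p$-part of this order, for which an elementary sieve suffices. This is enough because the corresponding limit of powers of $\ell$ is non-trivial at every place. This is done in Section \ref{secgen}.

\subsubsection{The root system $A_2$}
In one case $\Phi$ does not directly give elements of $\Ga\cap L$. In Section \ref{secA2} we obtain them from van der Waerden's theorem and an identity in ${\rm PGL}_3(\m F_p[T^{\pm1}])$.

\section{Notation}

Bold letters denote algebraic groups, and italic letters their points over $K=\prod K_s$. We set $|x|=\prod|x_s|_s$, with normalized absolute values. See \cite{BT} for the structure theory.

Suppose that a group is Zariski dense in each of finitely many connected algebraic groups. Then it meets every product of non-empty open subsets. Indeed, over a common algebraically closed field, the identity component of its closure in the product is irreducible and maps onto each factor. We call such elements \emph{generic}.

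\subsection{Horospherical subgroups}

Fix a maximal split torus $A$, a set $\Pi$ of simple relative roots, and the root groups $U_\alpha$. For $\theta\subset\Pi$, let $U_\theta$ be generated by the groups of the positive roots involving $\theta$. Let $P_\theta=L_\theta U_\theta$ be its normalizer, and $P^-_\theta$ the opposite parabolic subgroup.

Let $P=LU$ and $P^-=LU^-$ be opposite. Set $\chi=\det\Ad|_{\g u}$ and $P_0=\{x\in P:|\chi(x)|=1\}$. Every $g$ in the big cell $\Omega=U^-LU$ is uniquely written $g=v\,m(g)\,u$.

Choose a central cocharacter $\la:K^*\to L$ with positive weights on $\g u$. It defines a filtration $U^j$ of $U$. The quotients ${\rm gr}_j=U^j/U^{j+1}$ are linear representations of $L$, on which $\la(t)$ acts by $t^j$. Let $\kappa$ be the conjugation by $\la(t)$, for a fixed $t$ with all $|t_s|_s<1$. It contracts $U$.

For $\ell\in L$, let $C_\ell=\{u\in U:\ell^nu\ell^{-n}\to e\}$, and let $B_\ell$ be the group of elements with bounded $\ell$-orbit. Then $U=C_{\ell^{-1}}B_\ell C_\ell$, and $\langle C_\ell,C_{\ell^{-1}}\rangle$ is normal in $U$. These groups do not change if $\ell$ is replaced by a positive power, and some power of $\ell$ is semisimple.

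\begin{Lem}\label{roots}
$a)$ A normal subgroup of $U_\Pi$ containing $U_\alpha$ for all $\alpha\in\theta$ contains $U_\theta$.\\
$b)$ Let $\mb V=\mb U/\mathcal D\mb U$. For every maximal torus of $\mb L$, the group $\mb V$ is a vector group with a linear action of this torus. One has $V=U/[U,U]$.
\end{Lem}

\begin{proof}
$a)$ Over an infinite field, $U_\Pi$ is generated by the simple root groups \cite[Prop.~7]{Ab}. Now use $U_\Pi=U_\theta\rtimes(U_\Pi\cap L_\theta)$.

$b)$ Over a separable closure, $\mathcal D\mb U$ is the product of the root groups which occur in Chevalley's commutator formula for pairs of roots of $\mb U$. Then $\mb V$ is the product of the other root groups, and its linear structure descends.

Each root of $\mathcal D\mb U$ occurs in some commutator with a monomial which is linear in one variable. The only other monomial is $s^2t^3$ in type $G_2$, and its root is then also a sum of two long roots of $\mb U$. Hence ${\rm Lie}(\mathcal D\mb U)=\sum_{y\in U}(\Ad y-1)\g u$. So $[U,U]$ is open in $\mathcal D\mb U(K)$. Since it is $\kappa$-invariant, it is the whole group.
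\end{proof}

\begin{Def}
A subgroup $\Theta$ of $L$ \emph{fills} $U$ if $U$ is generated by finitely many groups $C_\ell$ with $\ell\in\Theta$.
\end{Def}

\begin{Lem}\label{fills}
If $\Theta$ normalizes no proper open subgroup of $U$, then $\Theta$ fills $U$.
\end{Lem}

\begin{proof}
Write $j=p^ej'$ with $j'$ prime to $p$. The $j$-th powers generate the ring $K^{p^e}$. So the graded pieces of a $\la(K^*)$-invariant subgroup of $U$ are $K^{p^e}$-submodules, and such subgroups satisfy the ascending chain condition. Hence the normal subgroup $X$ generated by all the $C_\ell$ is generated by finitely many of them.

Suppose $X\ne U$, and let $j$ be minimal with ${\rm gr}_jX\neq{\rm gr}_j$. Then $U/XU^{j+1}={\rm gr}_j/{\rm gr}_jX$ is a linear representation of $\Theta$ in which all eigenvalues have modulus one. By Burnside's theorem, $\Theta$ is bounded on an absolutely irreducible quotient, defined over a finite extension. The preimage in $U$ of an invariant compact open subgroup of this quotient is proper and $\Theta$-invariant. It is $\sigma$-compact of countable index, hence open. This is a contradiction.
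\end{proof}

\subsection{Horospherical lattices}

\begin{quotation}
Cocompactness can be tested by rescaling.
\end{quotation}

For a subgroup $N$ of $U$, let $N_\infty$ be the set of limits of sequences $\kappa^j(x_j)$ with $x_j\in N$. It is a closed subgroup.

\begin{Lem}\label{cone}
Let $W\subset U$ be a closed $\kappa$-invariant subgroup and let $N\subset W$ be a subgroup. Then $N$ is cocompact in $W$ if and only if $N_\infty=W$. This holds if $N$ is discrete of finite covolume in $W$.
\end{Lem}

\begin{proof}
Cocompactness clearly gives $N_\infty=W$. Conversely, choose a compact open subgroup $B$ of $W$ with $\kappa B\subset B$. If $N_\infty=W$, then $B\subset\kappa^j(N)\,\kappa B$ for $j\geq j_0$. This reads $\kappa^{-j}B\subset N\kappa^{1-j}B$, so $W=N\kappa^{-j_0}B$.

If $N$ has finite covolume, then for any compact open subgroup $B$ the image of $\kappa^{-j}B$ in $W/N$ has more than half of the volume for large $j$. It then meets all its translates, so $W=B\,\kappa^j(N)\,B$. Hence $N_\infty=W$.
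\end{proof}

\begin{Cor}\label{conecor}
$a)$ Let $N_i$ be cocompact in closed $\kappa$-invariant subgroups $W_i$. Then $\langle N_1,N_2\rangle$ and $[N_1,N_2]$ are cocompact in the closures of $\langle W_1,W_2\rangle$ and $[W_1,W_2]$. In particular, a lattice of $U$ projects onto a lattice of $V$.\\
$b)$ A subgroup of $U$ with cocompact image in $V$ is cocompact.
\end{Cor}

\begin{proof}
Part $a)$ is immediate from Lemma \ref{cone}. For $b)$, use induction on the nilpotency class: commutators of maximal length depend only on images in $V$.
\end{proof}

\begin{Lem}\label{mahler}
$a)$ Let $K_0$ be a local field embedded in the fields $K_s$, $s\in S_0\subset S$. A lattice of $U$ has Zariski dense image in $\prod_{s\in S_0}{\rm R}_{K_s/K_0}\mb U_s$.\\
$b)$ Let $\De_j$ be lattices of $U$ of bounded covolume, which meet a fixed neighborhood of $e$ trivially. Then a subsequence converges to a lattice.
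\end{Lem}

\begin{proof}
$a)$ A proper algebraic subgroup of a unipotent group leaves a non-constant regular function invariant. If the subgroup contained the lattice, this function would be bounded. But our group is an affine space.

$b)$ Let $c$ bound the covolumes. For a compact open subgroup $B$, the sets $\De_j\cap B$ are uniformly separated and have at least ${\rm vol}(B)/c$ elements. The same holds for a limit. Since $U$ is an increasing union of such $B$, the limit has covolume at most $c$. It is cocompact by Lemma \ref{cone}.
\end{proof}

\section{Orbits of rational parabolic subgroups}\label{secPhi}

In this section $\Ga$ is a discrete subgroup of $G$. A closed subgroup $H$ is \emph{$\Ga$-compact} if $\Ga\cap H$ is cocompact in $H$. A parabolic subgroup $P$ is \emph{rational} if $U$ is $\Ga$-compact. We then write $\De=\Ga\cap U$, and we note that $\Ga\cap P\subset P_0$.

\subsection{The orbit of $P_0$}

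\begin{Prop}\label{proper}
If $P$ is rational, then $\Ga P_0/P_0$ is closed and discrete in $G/P_0$.
\end{Prop}

\begin{proof}
Let $g_j=\ga_jx_j\to g$ with $\ga_j\in\Ga$ and $x_j\in P_0$. The lattices $x_j^{-1}\De x_j\subset g_j^{-1}\Ga g_j$ satisfy Lemma \ref{mahler}.b. After extraction they converge to a lattice $\De'$. Since $\Ga$ is discrete, each element of $g\De'g^{-1}$ belongs to $\ga_jU\ga_j^{-1}$ for large $j$.

The group $\De'$ is Zariski dense in $U$. By noetherianity, it has a finite subset which lies in no other conjugate of $U$. Hence $\ga_jP=gP$ for large $j$. As $\Ga\cap P\subset P_0$, the subsequence $\ga_jP_0$ is eventually constant.
\end{proof}

\begin{Cor}\label{inter}
$a)$ If $P$ and $P'$ are rational, then $U\cap U'$ and $P\cap U'$ are $\Ga$-compact. The parabolic subgroup $(P\cap P')U$, with radical $(P\cap U')U$, is rational.\\
$b)$ Under the assumptions of Theorem \ref{main}, the group $\Ga$ is irreducible.
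\end{Cor}

\begin{proof}
$a)$ Let $H$ be $U$ or $P_0$, so that $\Ga H/H$ is closed and discrete. Write $x\in H\cap U'$ as $c\delta$, with $c$ bounded and $\delta\in\Ga\cap U'$. Then $\delta H=c^{-1}H$ takes finitely many values, so $H\cap U'$ is $\Ga$-compact. Finally $P\cap U'=P_0\cap U'$, and this group normalizes $U$.

$b)$ Let $U$ be the horospherical subgroup of Theorem \ref{main}. Suppose that the kernel of $\Ga\to G_s$ is non-trivial. Being normal, it is Zariski dense in some $G_{s'}$. For a generic $\ga$ in it, $U\cap\ga U\ga^{-1}$ contains $U_s$ and has trivial $s'$-component. Since this group is $\Ga$-compact, the given lattice of $U$ is not irreducible.
\end{proof}

\subsection{The function $\Phi$}

\begin{quotation}
Following \cite{BM}, we take the determinant of a corner block of $\Ad g$.
\end{quotation}

Let $P$, $P^-$ be opposite and rational. Set $\De^-=\Ga\cap U^-$ and $\Ga_L=\Ga\cap L$. Let $\pi$ be the projection of $\g g$ onto $\g u$ along $\g p^-$, and set
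$$\Phi(g)=\det(\pi\circ\Ad g|_{\g u}).$$
Then $\Phi(g)=\chi(m(g))$ for $g\in\Omega$.

\begin{Prop}\label{Phi}
$a)$ The group $\Ga_L\De$ has finite index in $\Ga\cap P$.\\
$b)$ There is $c>0$ such that $|\Phi|\geq c$ on $\Ga\cap\Omega$.\\
$c)$ For every $C$, the set $\{\ga\in\Ga\cap\Omega:|\Phi(\ga)|\le C\}$ is a finite union of double cosets $\De^-\Ga_L\,\ga\,\De$. In particular, the elements $m(\ga)$ lie in finitely many cosets $\Ga_Lm$.
\end{Prop}

\begin{proof}
$a)$ Let $\ga=u\ell\in\Ga\cap P$. After multiplying on the left by $\De$, the element $u$ is bounded. Then $\ga P_0^-=uP_0^-$ takes finitely many values, by Proposition \ref{proper}.

$b)$ Let $\ga=vmu$. After multiplying on the left by $\De^-$, the element $v$ is bounded. The subgroup $v^{-1}\ga\De\ga^{-1}v$ of $v^{-1}\Ga v$ is a lattice of $U$, of covolume $|\Phi(\ga)|\,{\rm covol}(\De)$. It meets a fixed neighborhood of $e$ trivially, so this covolume is bounded below.

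$c)$ After multiplying on the right by $\De$, the element $u$ is bounded. By $b)$, the point $\ga^{-1}P_0^-=u^{-1}m^{-1}P_0^-$ stays in a compact set, so it takes finitely many values. Now apply $a)$ to $P^-$.
\end{proof}

For $\ga\in\Ga\cap UP^-$, write $\ga\in u(\ga)P^-$ with $u(\ga)\in U$. We call these elements $u(\ga)$ the \emph{cusps}.

\begin{Cor}\label{periodic}
For each cusp $u$ and each $\ell\in\Ga_L$, there is $n\geq1$ with $[\ell^n,u]\in\De$.
\end{Cor}

\begin{proof}
Apply Proposition \ref{Phi}.a to the rational pair $(P,uP^-u^{-1})$. It gives $n$ such that $u\ell^nu^{-1}\in\Ga$.
\end{proof}

\section{Generation of arithmetic groups}\label{secgen}

In this section $k$ is a global function field and $\mb G$ is an absolutely almost simple $k$-group. The groups $\mb P$, $\mb P^-$ are opposite proper parabolic $k$-subgroups, and $K=\prod_{s\in S}k_s$.

We embed $\mb G$ in a general linear group, using a basis of weight vectors of a $k$-cocharacter $\la$. Then $\mb L$ is block diagonal and $\mb U$, $\mb U^-$ are block unitriangular. For a non-zero ideal $\g a$ of $\cO$, we write $\mb G(\g a)$, $\mb U(\g a)$, \dots\ for the principal congruence subgroups.

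\subsection{Periodic points and congruence subgroups}

\begin{quotation}
We prove two lemmas, each of which is used twice.
\end{quotation}

Call $\mathcal R\subset\mb U(k)$ \emph{locally dense} if there is a finite set $T$ of places with the following property: for every finite set $T'$ of places disjoint from $T$, the closure of $\mathcal R$ in $\prod_{w\in T'}\mb U(k_w)$ has non-empty interior. In the next lemma, $k$ may be a finite product of global fields.

\begin{Lem}\label{rank}
Let $\ell\in\mb L(k)$ be semisimple and let $N\subset\mb U(k)$ be a subgroup normalized by $\ell$. Assume that the set of $u$ such that $[\ell^n,u]\in N$ for some $n\ge1$ is locally dense.

Then the image of $N$ in $\mb V(k)$ contains a finitely generated $\m F_p[\ell^{\pm1}]$-module $M$ with the following two properties. It projects onto a lattice of $\bigoplus_w(C_\ell\oplus C_{\ell^{-1}})(\mb V(k_w))$. Its projection to each $B_\ell(\mb V(k_w))$ is bounded.
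\end{Lem}

\begin{proof}
Let $V_1\subset\mb V(k)$ be the $\ell$-invariant summand on which the eigenvalues are those which are not roots of unity. The algebra $R=k[\ell]\subset{\rm End}(V_1)$ is a product of finite extensions of $F=\m F_p(\ell)$. Let $\La_1$ be the intersection of $V_1$ with the image of $N$. The $V_1$-component of each $u$ in our locally dense set lies in $F\La_1$.

Suppose that a non-zero $F$-linear form $\psi$ on $V_1$ kills $\La_1$. Choose a place $f$ of $F$ such that the set $T'$ of places of $k$ lying below a place of $R$ above $f$ is disjoint from $T$. Then $V_1\otimes_FF_f$ is a direct summand of $\prod_{w\in T'}V_1\otimes_k k_w$. So $\psi$ extends to a continuous, surjective, hence open map from this product to $F_f$. It vanishes on a set whose closure has interior points, which is absurd.

So $\La_1$ contains an $F$-basis of $V_1$. Let $M$ be the $\m F_p[\ell^{\pm1}]$-module it generates. It is a lattice in $V_1\otimes_F(F_0\times F_\infty)$, and it is bounded at all other places of $R$.
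\end{proof}

\begin{Lem}\label{congr}
Let $\Theta\subset\mb L(\cO)$ be a subgroup which fills $U$. Every finite index subgroup $N$ of $\mb U(\cO)$ normalized by $\Theta$ contains some $\mb U(\g a)$.
\end{Lem}

\begin{proof}
We may assume that $N$ is normal. A finite index subgroup $\Theta'$ of $\Theta$ acts trivially on $\mb U(\cO)/N$, so $N$ contains $N'=[\Theta',\mb U(\cO)]$. The closed group $N'_\infty$ contains $[\Theta',U]$, hence every $C_\ell$ with $\ell\in\Theta$. By Lemma \ref{cone}, $N'$ has finite index in $\mb U(\cO)$.

Moreover $N'$ is stable under conjugation by $\la(t)$ for all non-zero $t\in\cO$. The $j$-th graded piece of $\mb U(\cO)/N'$ is therefore a finite module over the ring generated by the $j$-th powers in $\cO$. It is killed by $t_j^j$ for some $t_j\neq0$. For $t=\prod t_j$ we get $\la(t)\mb U(\cO)\la(t)^{-1}\subset N'$, and this conjugate contains a congruence subgroup.
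\end{proof}

\subsection{A sieve}

\begin{Lem}\label{sieve}
For every $d\ge1$ and non-zero $b\in\cO$, there is $e$ with the following property. Let $f\in\cO[x_1,\dots,x_d]$ have degree at most $d$, and assume that the ideal of its coefficients contains $b$. Then $f$ takes on $\cO^d$ a non-zero value whose order at every prime is at most $e$.
\end{Lem}

\begin{proof}
The substitution $x_i=x^{(d+1)^i}$ preserves the coefficients. So, after changing $d$, we may assume that there is one variable. Choose $j$ with $d\sum_{\g p}|\cO/\g p|^{-j}<1/2$. By Lagrange interpolation, the $x$ with ${\rm ord}_{\g p}f(x)>jd+{\rm ord}_{\g p}b$ lie in at most $d$ classes modulo $\g p^j$.

Let $x$ range over the functions with poles of order at most $n$ along $S$, and set $\sigma=\sum_{s\in S}\deg s$. By Riemann--Roch, $x$ is equidistributed modulo $\g p^j$ when $j\deg\g p\le n\sigma-O(1)$. So half of the $x$ are good for all these primes, and we discard the roots of $f$. For the other primes, $\deg\g p\cdot{\rm ord}_{\g p}f(x)\le dn\sigma+O_f(1)$. This gives ${\rm ord}_{\g p}f(x)\le jd+1$ when $n$ is large.
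\end{proof}

\subsection{The generation theorem}\label{secRV}

\begin{Prop}\label{RV}
Assume that $\mb G$ is simply connected, of $S$-rank at least two, and that $\mb L(\cO)$ fills $U$ and $U^-$. Then $E(\g a)=\langle\mb U(\g a),\mb U^-(\g a)\rangle$ has finite index in $\mb G(\cO)$.
\end{Prop}

\begin{proof}
The group $H(\g a)=\langle\mb P(\g a),\mb P^-(\g a)\rangle$ normalizes $E(\g a)$. By Margulis' normal subgroup theorem \cite[VIII.2.6]{Ma91}, it suffices to show that $H(\g a)$ has finite index.

\medskip\noindent{\bf First step}: the groups $H(\g a)$ define a group topology on $\mb G(k)$.

We must show that $H=gH(\g a)g^{-1}$ contains some $H(\g b)$. The group $\mb G(k)$ is generated by $\mb P(k)$ and $\mb P^-(k)$, and the claim is clear for $g\in\mb L(k)$. So by symmetry we may take $g\in\mb U(k)$. Then $H$ contains some $\mb P(\g b)$, and we need a congruence subgroup in $N=H\cap\mb U^-(k)$.

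Let $v\in\mb U^-(\g a)$ satisfy $gv\in v'\mb P(k)$ with $v'\in\mb U^-(k)$. Since $H$ contains $gv\mb P(\g a)(gv)^{-1}$, it contains a congruence subgroup of $v'\mb Lv'^{-1}$. So for $\ell\in\mb L(\g b)$ we have $[\ell^n,v']\in N$ for some $n$. The map $v\mapsto v'$ is a local isomorphism at $e$. By strong approximation in $\mb U^-$, these $v'$ form a locally dense set.

Choose semisimple elements $\ell_i\in\mb L(\g b)$, finite in number, such that the $C_{\ell_i}$ generate $U^-$. Let $\Theta$ be the group they generate, and apply Lemma \ref{rank} to each $\ell_i$. We get a finite subset of $N$ whose $\Theta$-conjugates generate a group $N_1$ with bounded denominators. The image $\La$ of $N_1$ in $V^-$ satisfies $\La_\infty\supset C_{\ell_i}(V^-)$ for all $i$, so it is cocompact. By Corollary \ref{conecor}.b, $N_1$ is commensurable with $\mb U^-(\cO)$. Lemma \ref{congr} concludes.

Let $\widehat G$ be the two-sided completion of $\mb G(k)$ for this topology. It is a Polish group, in which the closures $\widehat H(\g a)$ form a basis of open subgroups. Let $\mathcal C$ be the kernel of the natural map $\rho:\widehat G\to\mb G(\m A^S)$, where $\m A^S$ is the ring of adeles away from $S$.

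\medskip\noindent{\bf Second step}: an element which centralizes $\mathcal C$.

Let $\Psi(g)$ be the product of the leading principal block minors of $g$. It is non-zero exactly on the big cell. If $g=vq$ with $v\in\mb U^-$ and $q\in\mb P$, the entries of $v^{\pm1}$ and $q^{\pm1}$ are integral polynomials in $g$ divided by a fixed power of $\Psi(g)$.

Parametrize $\mb U^-$ by a polynomial map $v(x)$, with coefficients in $\cO$ and $v(0)=e$. Every coset $g\mb U^-$ meets the big cell. So the coefficients of $\Psi(gv(x))$, as functions of $g$, have no common zero. By the Nullstellensatz there is $b\ne0$ which lies in the ideal of these coefficients for all $g\in\mb G(\cO)$.

Let $\g a=t\cO$ and $g\in\mb G(\g a)$. Since $\Psi(g)$ is prime to $t$, the ideal of coefficients of $\Psi(gv(tx))$ still contains $b$. By Lemma \ref{sieve}, we can multiply $g$ on the right by an element of $\mb U^-(\g a)$ so that $\Psi(g)\neq0$ and
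\begin{equation}\label{mult}
{\rm ord}_{\g p}\Psi(g)\le e\quad\mbox{for all $\g p$, with $e$ independent of $g$ and $\g a$.}
\end{equation}

Fix a semisimple $\ell\in\mb L(\cO)$ of infinite order, whose eigenvalues generate a torsion-free group. Write
$$\ell^ng\ell^{-n}=(\ell^nv\ell^{-n}v^{-1})\;g\;(q^{-1}\ell^nq\ell^{-n}).$$
If $\ell^n\equiv1$ modulo a fixed large power of $\Psi(g)$, the outer factors lie in $\mb U^-(\g a)$ and $\mb P(\g a)$. Indeed, at the primes dividing $\g a$, the elements $v$ and $q$ are congruent to $1$ modulo $\g a$.

By \eqref{mult}, and because the characteristic is $p$, the $p$-part of the order of $\ell$ modulo this power divides a fixed number $p^c$. Choose integers $n_j$ which tend to $p^c$ in $\m Z_p$ and to $0$ in every other $\m Z_l$. The sequence $\ell^{n_j}$ has a limit $\widehat\ell$ in $\widehat G$.

Let $z\in\mathcal C$. The coset $z\widehat H(\g a)$ contains an element $g\in\mb G(\g a)$, which we may take to satisfy \eqref{mult}. As $\ell$ normalizes $H(\g a)$, we get $\widehat\ell z\widehat\ell^{-1}\in\widehat H(\g a)\,z\,\widehat H(\g a)$. This holds for all $\g a$, so $\widehat\ell$ commutes with $z$.

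\medskip\noindent{\bf Third step}: $\mathcal C$ centralizes $E(\g a)$.

The centralizer $\mathcal Z$ of $\mathcal C$ is closed and normal, and it contains $\widehat\ell$. The closure of $\mb U(k)$ in $\widehat G$ is $\mb U(\m A^S)$. Fix $w\notin S$, and let $\ell_w$ be the $w$-component of $\rho(\widehat\ell)$. An eigenvalue $\mu\ne1$ of $\ell$ is not a root of unity, so $\lim\mu^{n_j}\neq1$ at $w$. Thus $\ell_w$ and $\ell$ have the same fixed vectors in each ${\rm gr}_j$.

The group $\mathcal Z_w=\mathcal Z\cap\mb U(k_w)$ contains $[\ell_w,\mb U(k_w)]$. Working through the filtration, we get $\mb U(k_w)=\mathcal Z_w\,\mb U^\ell(k_w)$, where $\mb U^\ell$ is the centralizer of $\ell$. Hence $[\ell,x]\in\mathcal Z_w$ for all $x\in\mb U(k)$ and all $w$. As $\mathcal Z$ is closed, $[\ell,x]\in\mathcal Z$.

So $\mathcal Z$ contains a non-central element of $\mb G(k)$. By Tits' simplicity theorem \cite{Ti64}, it contains $\mb U(k)$ and $\mb U^-(k)$.

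\medskip\noindent{\bf Fourth step}: conclusion.

The closure of $H(\g a)$ in $\mb G(\m A^S)$ is open. Indeed, $\mb G$ is simply connected, so the groups $\mb U(\g a\cO_w)$ and $\mb U^-(\g a\cO_w)$ generate an open subgroup of $\mb G(k_w)$, equal to $\mb G(\cO_w)$ for almost all $w$ (see \cite[\S2]{Ra76}). A continuous homomorphism of Polish groups is open if the closure of the image of each neighborhood of $e$ is a neighborhood of $e$ \cite{Br}. Hence $\rho$ is open, and $\mb G(\g b)\subset\mathcal C\,\widehat H(\g a)$ for some $\g b$.

By the third step, $\mb G(\g b)$ normalizes the closure $\widehat E(\g a)$. So it normalizes the infinite subgroup $\widehat E(\g a)\cap\mb G(k)$ of $H(\g a)$. By the normal subgroup theorem, $H(\g a)$ has finite index.
\end{proof}

\section{Arithmeticity of $\Ga$}\label{secari}

We return to the group $G$ of the introduction, of rank at least two.

\begin{Prop}\label{arith}
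Let $\Ga$ be a discrete irreducible subgroup of $G$, and let $P$, $P^-$ be opposite rational proper parabolic subgroups. If $\Ga_L$ fills $U$ and $U^-$, then $\Ga$ is an arithmetic lattice.
\end{Prop}

We use the following result of Pink \cite[Thm.~3.6]{Pi98}, \cite[Thm.~0.2]{Pi00}.

\begin{Fact}\label{pink}
Let $k_1$ be a finite product of global fields and let $\mb G_1$ be a $k_1$-group with absolutely simple adjoint fibers. Let $\Ga\subset\mb G_1(k_1)$ be finitely generated and Zariski dense in each fiber. Then there exist
\begin{itemize}
\item a subring $k$, which is a product of global fields and over which $k_1$ is finite,
\item a $k$-group $\mb G$ with absolutely simple adjoint fibers,
\item an isogeny $\varphi:\mb G_{k_1}\to\mb G_1$ such that $\Ga\subset\varphi(\mb G(k))$,
\end{itemize}
with the following property. For some finite set $T$ of places, the closure of $\varphi^{-1}(\Ga)$ in $\mb G(\m A_k^T)$ contains the image of an open subgroup of the adelic points of the simply connected cover.
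\end{Fact}

\begin{proof}[Proof of Proposition \ref{arith}]
Choose a finitely generated $\Theta\subset\Ga_L$ which fills $U$ and $U^-$. The group $U\rtimes\Theta$ is compactly generated, so its cocompact lattice $\De\rtimes\Theta$ is finitely generated. Thus $\De$ is generated by the $\Theta$-conjugates of a finite set, and so is $\De^-$.

A discrete group containing a lattice is commensurable with it. So we may assume $\Ga=\langle\De,\De^-,\Theta\rangle$. This group is finitely generated, and Zariski dense because irreducibility forces $U_s\neq\{e\}$ for all $s$. Let $\La$ be the image of $\De$ in $V$. It is a lattice by Corollary \ref{conecor}.

\medskip\noindent{\bf First step}: each projection $\Ga_s$ is defined over a global subfield of $K_s$.

Choose a semisimple $\ell\in\Theta$ with an eigenvalue $\mu$ on $V_s$ of modulus different from one. Let $f$ be a corresponding eigenform, and set $F=\m F_p(\mu)$.

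Let $B$ be an $\ell$-invariant compact open subgroup of $B_\ell(V)$, and set $O=C_\ell(V)\oplus B\oplus C_{\ell^{-1}}(V)$. As above, $\La\cap O$ is finitely generated over $\m F_p[\ell^{\pm1}]$. Each element of $V$ is sent into $O$ by some $\ell^n-1$. By Corollary \ref{periodic}, the numbers $f(u(\ga))$ therefore lie in an $F$-subspace of $\overline K_s$ of finite dimension $r$.

Let $F'$ be the algebraic closure of the field generated by the eigenvalues of $\Ad\Ga_s$. It has finite transcendence degree. Suppose $F'\neq\overline F$. Choose automorphisms $\sigma_0,\dots,\sigma_r$ of $\overline K_s$ over $\overline F$ such that the fields $\sigma_i(F')$ are distinct.

The field $F'$ is unchanged by isogenies and by passing to finite index subgroups. So, by Goursat's lemma, $\Ga$ is Zariski dense in $\prod_i\mb G_s^{\sigma_i}$. However, the $\sigma_i$ are linearly dependent on our $r$-dimensional space. This gives a non-trivial relation $\sum b_i\,\sigma_i(f(u(\ga)))=0$ for generic $\ga$. It contradicts Zariski density, since $f\circ u$ is a non-constant rational function.

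Hence $F'=\overline F$. By Burnside's theorem, the image of $\Ga_s$ in a non-trivial irreducible representation of $\mb G_s$ preserves an $\overline F$-form. Isogenies are finite and defined over $\overline F$. So $\Ga_s$ lies in the $\overline F$-points of an $\overline F$-form of $\mb G_s$.

Consider now the space of matrix coefficients of $\Ad$, as functions on $\Ga$. It is defined over $\overline F$, and also over a finitely generated subfield of $K_s$. Its smallest field of definition $F_s$ is thus a global subfield of $K_s$. The Zariski closure of $\Ga$, acting on the $F_s$-form of this space, is an $F_s$-form of $\mb G_s$.

\medskip\noindent{\bf Second step}: the model is the given group.

Apply Fact \ref{pink} with $k_1=\prod F_s$, and view $\Ga$ inside $\mb G(k)$. Let $\mb U$ be the Zariski closure of $\De$ in $\mb G$. Each $s\in S$ induces a place of $k$.

Let $S_w$ be the set of $s$ inducing a given place $w$. By Lemma \ref{mahler}.a, the map $\mb U_{k_w}\to\prod_{s\in S_w}{\rm R}_{K_s/k_w}\mb U_s$ is dominant. Comparing dimensions, $S_w$ is a single element $s$, and $K_s=k_w$.

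For the same reason, the Weil restriction from $K_s$ to $K_s^p$ of $\varphi:\mb U\to\mb U_s$ is dominant, so its kernel is finite. Now a non-trivial isogeny of adjoint simple groups kills the Frobenius kernels of all root groups of some length. The group $\mb U$ has roots of every length, and the Weil restriction of such a kernel has positive dimension. Hence $\varphi$ is an isomorphism.

We have obtained $K_s=k_s$ and $\mb G_s=\mb G_{k_s}$. The groups $\mb P$ and $\mb P^-$ are defined over a purely inseparable extension of $k$, and over the separable extension $k_s$. So they are defined over $k$.

\medskip\noindent{\bf Third step}: integrality.

By Fact \ref{pink}, the cusps form a locally dense subset of $\mb U(k)$. By Corollary \ref{periodic}, Lemma \ref{rank} applies to $N=\De$ and to any semisimple $\ell\in\Theta$. If $\ell$ had an eigenvalue on $\mb V$ which is not a unit at some $w\notin S$, then infinitely many elements of $M\subset\La$ would be bounded in $V$. This is impossible.

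The weights of $\mb V$ generate the root lattice. So all eigenvalues of $\Ad\Theta$ are units outside $S$. By Burnside's theorem and finite generation, $\Theta$ is bounded at every $w\notin S$. Hence a finite index subgroup of $\Theta$ lies in $\mb L(\cO)$.

It follows that $\De$ has bounded denominators. Being a lattice, it is commensurable with $\mb U(\cO)$. Since it is irreducible, $k$ is a field. Likewise $\De^-$ is commensurable with $\mb U^-(\cO)$.

\medskip\noindent{\bf Fourth step}: conclusion.

By Lemma \ref{congr}, $\Ga$ contains congruence subgroups of $\mb U$ and $\mb U^-$. Each element of $\Theta$ has a power which lifts to an integral point of the simply connected cover $\widetilde{\mb G}$. So Proposition \ref{RV} applies, and $\Ga$ contains the image of a finite index subgroup of $\widetilde{\mb G}(\cO)$. The map $\widetilde G\to G$ is proper with cocompact image. Therefore this image is a lattice, commensurable with $\Ga$ and with $\mb G(\cO)$.
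\end{proof}

\section{Reduction steps}\label{secred}

From now on $\Ga$ satisfies the assumptions of Theorem \ref{main}. It is irreducible by Corollary \ref{inter}.b. We look for a pair to which Proposition \ref{arith} applies.

\subsection{Two lemmas}

Call a rational parabolic subgroup \emph{minimal} if its unipotent radical has the largest possible dimension.

\begin{Lem}\label{minimal}
Two minimal rational parabolic subgroups $P$, $P'$ have a common Levi subgroup. For generic $\ga\in\Ga$, the group $\ga P\ga^{-1}$ is opposite to $P$.
\end{Lem}

\begin{proof}
Corollary \ref{inter}.a gives $P\cap U'\subset U$ and $P'\cap U\subset U'$, which is the first claim. For generic $\ga$, the group $\ga U\ga^{-1}$ is conjugate under $P$ to a subgroup of $U_\Pi^-$. This subgroup meets $L$ trivially, so it is $U^-$.
\end{proof}

The next lemma holds for any parabolic subgroup $LU$. For $a$ in a split torus of $L$, let $\g u=\g u_a^>\oplus\g u_a^\le$ be the decomposition into expanded and non-expanded parts. Call $m\in L$ \emph{$a$-transverse} if $\Ad m(\g u_a^>)\cap\g u_a^\le=0$. This is a non-empty Zariski open condition.

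\begin{Lem}\label{expand}
Let $c\in L$, and let $m_j\in L$ converge to an $a$-transverse element. If an open subgroup $O$ of $U$ is normalized by $a^jm_ja^jc$ for infinitely many $j>0$, then $O\supset C_{a^{-1}}$.
\end{Lem}

\begin{proof}
Choose a compact open subgroup $B$ of $C_{a^{-1}}$ with $a^{-1}Ba\subset B$ and $c^{-1}Bc\subset O$. Then $O\supset a^jm_jBm_j^{-1}a^{-j}$. Choose a compact open subgroup $B'\subset O$ of $B_aC_a$ with $aB'a^{-1}\subset B'$. By the inverse function theorem, $m_jBm_j^{-1}B'$ contains a fixed neighborhood $B''$ of $e$ for large $j$. So $O\supset a^j(B''\cap C_{a^{-1}})a^{-j}$, and these sets exhaust $C_{a^{-1}}$.
\end{proof}

\subsection{When two conjugates are not opposite}

\begin{quotation}
Here we enlarge $P$ and use unipotent elements of the Levi subgroup.
\end{quotation}

\begin{Prop}\label{caseI}
Let $P=P_\theta$ be minimal rational. Assume that a $\Ga$-conjugate $P'$ of $P$ is neither equal nor opposite to $P$. Then $\Ga$ is an arithmetic lattice.
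\end{Prop}

\begin{proof}
We use the following rule. Let $\theta_1\subset\theta$, and let $W\subset U_{\theta_1}$ be a $\Ga$-compact subgroup which is normalized by $L$ and contains $U_\alpha$ for all $\alpha\in\theta_1$. Then $P_{\theta_1}$ is rational. Indeed, by Lemma \ref{roots}.a, the group $U_{\theta_1}$ is the normal closure of $W$ in $U$, and Corollary \ref{conecor}.a applies.

\medskip\noindent{\bf First step}: a larger rational pair.

Take for $L$ a common Levi subgroup of $P$ and $P'$. Apply the rule to $W=U\cap U'$ and $\theta_1=\{\alpha\in\theta:U_\alpha\subset U'\}$. The set $\theta_1$ is neither empty nor equal to $\theta$, so $Q=P_{\theta_1}$ is rational, with $P\subsetneq Q\subsetneq G$.

Let $P^-$ be rational and opposite to $P$. The group $(Q\cap P^-)U_Q$ is again minimal rational. Its radical meets a Levi subgroup of $Q$ in the $\Ga$-compact group $U^-\cap Q$. Replace $P$ by this group, and write $\theta=\theta_1\sqcup\theta_2$ with $Q=P_{\theta_1}$. The rule now shows that $P_{\theta_2}$ is rational.

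Choose again a rational $P^-$ opposite to $P$, and put the pair in standard position. The rule, applied in $U^-$ to $U^-\cap P_{\theta_2}$, shows that $P^-_{\theta_1}$ is rational.

We may therefore choose a minimal non-empty $\theta_1\subsetneq\theta$ such that $Q=P_{\theta_1}$ and $Q^-=P^-_{\theta_1}$ are both rational. The groups $R=U\cap L_Q$ and $R^-=U^-\cap L_Q$ are $\Ga$-compact. They generate a normal subgroup $M^+$ of $L_Q$.

Let $\theta_1'\neq\emptyset$ be the set of roots of $\theta_1$ adjacent to a simple root of $M^+$. By Lemma \ref{roots}.a, the closure of $[M^+,U_Q]$ is $U_{\theta_1'}$. It is generated by $[R,U_Q]$ and $[R^-,U_Q]$. Corollary \ref{conecor}.a, used in $RU_Q$, in $R^-U_Q$ and then in $U_Q$, shows that it is $\Ga$-compact. The same holds on the opposite side. By minimality, $\theta_1'=\theta_1$.

\medskip\noindent{\bf Second step}: $\Ga\cap L_Q$ fills $U_Q$.

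Let $O\subset U_Q$ be an open subgroup normalized by $\Ga\cap L_Q$. The proof of Lemma \ref{minimal}, applied inside $L_Q$, gives $\ga_0\in\Ga\cap M^+$ such that $\ga_0R\ga_0^{-1}$ is opposite to $R$. Write $\ga_0=rnr'$, with $r,r'\in R$ and with $n$ exchanging $R$ and $R^-$.

Using the sum of the coroots of $R$, choose a central element $a$ of $L$ which expands $R$ and satisfies $nan^{-1}=a^{-1}$. Choose $x\in R$ with $xn\in R^-LR$. Then $xn$ is $a$-transverse. By Lemma \ref{cone}, there are $\delta_j\in\Ga\cap R$ such that $x_j=a^{-j}\delta_jra^j$ tends to $x$. We have
$$\delta_j\ga_0=a^j(x_jn)a^jr'.$$
Lemma \ref{expand} gives $O\supset C_{a^{-1}}$. By symmetry, $O\supset C_a$.

Since $a$ centralizes $B_a$, it normalizes $O$. The normalizer of $O$ is closed and contains $a$, $\Ga\cap R$ and $\Ga\cap R^-$. So it contains $R$ and $R^-$, hence $M^+$. Therefore $O$ contains $C_\ell$ for all $\ell\in M^+$.

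These groups generate a normal subgroup of $Q$. It contains $U_\alpha$ for all $\alpha\in\theta_1'=\theta_1$. By Lemma \ref{roots}.a, $O=U_Q$. By Lemma \ref{fills}, $\Ga\cap L_Q$ fills $U_Q$, and likewise $U_Q^-$. Proposition \ref{arith} concludes.
\end{proof}

\subsection{When all conjugates are opposite}\label{secII}

\begin{quotation}
Here the function $\Phi$ produces the elements of $\Ga_L$.
\end{quotation}

Let $P$ be minimal rational, and assume that any two distinct $\Ga$-conjugates of $P$ are opposite. Fix $P^-=\ga_0P\ga_0^{-1}\neq P$. Write $\ga_0=nu_0$, with $u_0\in U$ and with $n$ exchanging $P$ and $P^-$. For $\ga\in\Ga\smallsetminus P^-$, the elements $\ga n$ and $\ga\ga_0$ lie in $\Omega$, and $m(\ga n)=m(\ga\ga_0)$.

For $X\in U$, set $F(X)=\Phi(Xn)$. Then $F(e)=0$, and $|F|$ is invariant under conjugation by $L_0=L\cap P_0$. Proposition \ref{Phi}.b gives
\begin{equation}\label{Fmin}
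|F(X)|\geq c\quad\mbox{for all }X\in\De\smallsetminus\{e\}.
\end{equation}
So the $L_0$-conjugates of $\De$ meet a fixed neighborhood of $e$ trivially. The same holds for $\De^-$.

\begin{Prop}\label{caseII}
In this situation $\Ga$ is an arithmetic lattice, unless $S$ has one element and the relative root system is $A_2$.
\end{Prop}

\begin{proof}
Let $w_0\in nL$ represent the longest element of the Weyl group, and set $\iota=-w_0$. The character $\chi$ is $\iota$-invariant and involves every simple root. So $\alpha+\iota\alpha$ is proportional to $\chi$ only if $\Pi=\{\alpha,\iota\alpha\}$, which is the excluded case. We can therefore choose $a\in A\cap L_0$ such that $w_0aw_0^{-1}=a^{-1}$ and $|\alpha(a)|\ne1$ for all $\alpha\in\Pi$.

Let $O\subset U$ be an open subgroup normalized by $\Ga_L$. By Lemma \ref{mahler}, after extraction, $a^{-j}\De a^j$ and $a^{-j}\De^-a^j$ converge to lattices. These generate a Zariski dense group. Choose $g$ in this group such that $gw_0\in\Omega$ and $m(gw_0)$ is $a$-transverse.

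There are $\ga_j\in\Ga$ such that $g_j=a^{-j}\ga_ja^j$ tends to $g$. Write $n=w_0m_0$. Since $\ga_jw_0=a^j(g_jw_0)a^j$, we have
$$m(\ga_j\ga_0)=a^j\,m(g_jw_0)\,a^j\,m_0.$$
So $|\Phi(\ga_j\ga_0)|$ is bounded. By Proposition \ref{Phi}.c, infinitely many of these elements lie in a single coset $\Ga_Lm_1$. Lemma \ref{expand}, with $c=m_0m_1^{-1}$, gives $O\supset C_{a^{-1}}$.

The argument applies to all $L$-conjugates of $a$ and $a^{-1}$. The resulting groups generate a normal subgroup of $P$ which contains $U_\alpha$ for all $\alpha\in\theta$. By Lemma \ref{roots}.a, $O=U$. So $\Ga_L$ fills $U$, and likewise $U^-$. Proposition \ref{arith} concludes.
\end{proof}

\section{The root system $A_2$}\label{secA2}

We keep the notation of Section \ref{secII}. By Tits' classification \cite{Ti66}, the remaining case is $G={\rm PGL}_3(D)$, with $D$ a central division algebra over the local field $K$. The group $U$ consists of the matrices
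$$(x,y,z)=\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix}.$$
If $\Ga_L$ is infinite, it contains an element ${\rm diag}(a_1,a_2,a_3)$ with $|a_1|=|a_3|\neq|a_2|$. It then fills $U$ and $U^-$, and Proposition \ref{arith} applies. \emph{We assume that $\Ga_L$ is finite, and we seek a contradiction.}

Let $Z$ be the center of $U$. The group $\De$ gives lattices $\La\subset V=D^2$ and $\La_Z\subset Z=D$. The commutator $\omega((x,y),(x',y'))=xy'-x'y$ sends $\La\times\La$ into $\La_Z$. Let $T_0=\{{\rm diag}(1,t,1):t\in K^*\}\subset L_0$.

\subsection{Construction of the global field}

\begin{Lem}\label{flc}
$a)$ For every $C$, the coordinate $z$ takes finitely many values modulo $\La_Z$ on the elements of $\De$ with $|xy|\le C$.\\
$b)$ One has $xy\neq0$ for all non-zero $(x,y)\in\La$.
\end{Lem}

\begin{proof}
$a)$ After multiplying by $\La_Z$, we may assume that $z$ is bounded. Such elements $X$ are $T_0$-conjugate to bounded ones, so $|F(X)|$ is bounded. As $\Ga_L$ is finite, Proposition \ref{Phi}.c shows that $m(Xn)$ takes finitely many values. For the antidiagonal permutation matrix $w_0$, the Levi part of $Xw_0$ is a matrix ${\rm diag}(z,*,*)$ of reduced norm $\pm1$. So $z$ takes finitely many values.

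$b)$ Suppose that $(x,0)\in\La$ with $x\ne0$. The kernel $\{y=0\}$ of $\omega((x,0),\cdot)$ then meets $\La$ in a lattice. So $\De$ contains a lattice of the group $\{(x,0,z)\}$, and hence non-trivial elements of this group with $z$ arbitrarily small. Their $T_0$-conjugates approach $e$, which contradicts \eqref{Fmin}. The case $x=0$ is symmetric.
\end{proof}

After conjugating by $L$, we may assume that $\De$ contains an element $u=(1,1,z_0)$.

\begin{Lem}\label{field}
There is a global field $k$ with completion $K$ such that $V_k=k\La$ is a $k$-form of $V$, and $\La$ has finite index in an $\cO$-lattice of $V_k$.
\end{Lem}

\begin{proof}
Let $\mathcal E$ be the ring of $f\in{\rm End}_K(Z)$ which send a finite index subgroup of $\La_Z$ into $\La_Z$. Set $\xi_1=(1,1)$, and choose $\xi_2=(x_2,y_2)\in\La$ with $|x_2|\neq|y_2|$.

The kernel $\{(q,q)\}$ of $\omega(\xi_1,\cdot)$ meets $\La$ in a lattice. For $\xi=(x,y)\in\La$, the map $e_\xi(q)=xq-qy$ sends this lattice into $\La_Z$, and $e_{\xi_2}$ is invertible. So $e_\xi e_{\xi_2}^{-1}\in\mathcal E$. These elements generate the $K$-algebra ${\rm End}_K(Z)$.

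Hence $\mathcal E$ is a prime ring with a polynomial identity, and its center $k=\mathcal E\cap K$ is a field. Such a ring is central simple and finite-dimensional over $k$ \cite{Ro}. Thus $\mathcal E\otimes_kK={\rm End}_K(Z)$.

The map $(\omega(\xi_1,\cdot),\omega(\xi_2,\cdot))$ identifies $V$ with $Z^2$, and $\La$ with a finite index subgroup of $\La_Z^2$. So every element of $k^*$ commensurates $\La$. Moreover the injective $K$-linear map $\xi\mapsto\omega(\xi,\cdot)$ sends $\La$ into $\mathcal E^2$. Hence $V_k$ is a $k$-form, and $k$ is infinite.

Let $\tau\in k$ with $|\tau|>1$. Then $\La\subset\tau\La+\Sigma$ for a finite set $\Sigma\subset\La$. By induction on the norm, $\La$ lies in a finitely generated $\m F_p[\tau]$-module. Given finitely many $c_i\in k$, some non-zero $\xi\in\La$ satisfies $c_i\xi\in\La$ for all $i$. So $[k:\m F_p(\tau)]$ is at most the rank of this module, and $k$ is a global field.

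Now choose $\tau$ with a single pole, at the place $s$ induced by $K$. Then $\La$ lies in an $\cO$-lattice of $V_k$, which is discrete in $V_k\otimes k_s$. Since $\La$ is cocompact in $V$, we get $k_s=K$, and the index is finite.
\end{proof}

For $\xi\in\La\smallsetminus\{0\}$, the images under $\omega(\xi,\cdot)$ of this $\cO$-lattice are all commensurable with $\La_Z$. So they span the same $k$-form $Z_k$ of $Z$, and $\La_Z\cap Z_k$ has finite index in $\La_Z$.

\begin{Lem}\label{form}
There is a $k$-form $\mb G$ of $G$ such that $\Ga\subset\mb G(k)$.
\end{Lem}

\begin{proof}
We first show that the image $\eta\in V$ of a cusp $u'$ lies in $V_k$. Lemma \ref{flc}.a applies both to $\Ga$ and to $u'^{-1}\Ga u'$. Conjugation by $u'^{-1}$ adds $\omega(\xi,\eta)$ to the coordinate $z$ of an element above $\xi$. So $\omega(\xi,\eta)$ takes finitely many values modulo $Z_k$ on the $\xi=(x,y)\in\La$ with $|xy|\le C$.

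For $C$ large, Minkowski's argument and Lemma \ref{flc}.b give such $\xi$ with $y\to0$ and $|x|\to\infty$. Taking a difference, we find $\xi\in\La$ with $|x|>|y|$ and $\omega(\xi,\eta)\in Z_k$. In the same way we find $\xi'\in\La$ with $|x'|<|y'|$ and $\omega(\xi',\eta)\in Z_k$. The isomorphism $(\omega(\xi,\cdot),\omega(\xi',\cdot))$ sends $V_k$ onto $Z_k^2$. Hence $\eta\in V_k$.

Let $\g s=[\g g,\g g]$, which is a form of $\g{psl}_{3d}$ with $d=\deg D$. In every characteristic it is an absolutely irreducible module, and the group embeds in ${\rm GL}(\g s)$. Let $\pi_1:\g s\to V$ be the superdiagonal block.

Choose $\zeta\neq0$ in $Z$ such that $t\zeta\in\La_Z$ for infinitely many $t\in k$. For $\ga\in\Ga$, the image in $V$ of $u(\ga\,(t\zeta)\,\ga^{-1})$ is a rational function of $t$, regular at $0$. It takes values in $V_k$ for infinitely many $t\in k$, so it is defined over $k$. Its derivative at $0$ gives $\pi_1(\Ad\ga\,\zeta)\in V_k$.

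The maps $\pi_1\circ\Ad\ga$ have no common kernel on $\g s$. So the $k$-span of $\Ad\Ga\,\zeta$ is a $\Ga$-invariant $k$-form of $\g s$. Take for $\mb G$ the Zariski closure of $\Ga$.
\end{proof}

As in Section \ref{secari}, the groups $P$ and $P^-$ are defined over $k$. Hence so is $T_0$, the neutral component of $\ker\chi$ in the center of $L$. This torus is anisotropic over $k$, since otherwise its weight spaces in $V$ would meet $\La$, contrary to Lemma \ref{flc}.b. By Dirichlet's unit theorem, $T_0(\cO)$ contains an element $\ell={\rm diag}(1,t,1)$ with $|t|\neq1$.

In the simply connected cover, the cocharacter $\la(t)={\rm diag}(t,1,t^{-1})$ is defined over $k$. The equation $[E_{12}+E_{23},Y]=d\la(1)$ has a unique subdiagonal solution $Y=E_{21}+E_{32}$, which is therefore rational. So there is $v\in\mb U^-(k)$ whose subdiagonal entries are both equal to $1$.

\subsection{An identity}

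\begin{quotation}
We find a relation which is stable under the substitutions $T\mapsto T^n$.
\end{quotation}

Set $u_i=\ell^iu\ell^{-i}$ and $v_i=\ell^iv\ell^{-i}$. One computes
$$u_iu_j^{-1}=(t^{-i}-t^{-j},\;t^i-t^j,\;1-t^{j-i}).$$
This is the value at $T=t$ of a matrix $u_{ij}(T)$ with entries in $\m F_p[T^{\pm1}]$, independent of $z_0$. In the same way $v_iv_j^{-1}=v_{ij}(t)$. Set $\ell(T)={\rm diag}(1,T,1)$.

\begin{Lem}\label{identity}
In ${\rm PGL}_3(\m F_p(T))$, some power $\ell(T)^r$ with $r\ge1$ is a word in the $u_{ij}(T)$ and $v_{ij}(T)$.
\end{Lem}

\begin{proof}
Let $N$ be the group generated by the $u_{ij}(T)$ and $v_{ij}(T)$. It is normalized by $\ell(T)$. Set $\Xi=N\langle\ell(T)\rangle$.

All these matrices are unitary for the involution $T\mapsto T^{-1}$ and the form $E_{13}-E_{22}+E_{31}$. So $\Xi$ is discrete in ${\rm PGL}_3(\m F_p((T^{-1})))$. By Corollary \ref{conecor}.b, it contains lattices of the upper and lower unitriangular groups. The group $\langle\ell(T)\rangle$ fills both of them.

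By Proposition \ref{arith}, $\Xi$ is a lattice, so it has Kazhdan's property (T). Hence its cyclic quotient $\Xi/N$ is finite.
\end{proof}

Let $d$ bound the absolute values of the indices occurring in this word.

\subsection{End of the proof}

The images of the $u_i$ in $V$ have bounded denominators, so they lie in finitely many cosets of $\La$. The same holds for the $v_i$, because $U^-$ is $\Ga$-conjugate to $U$. Color each $i\in\m Z$ by this pair of cosets. One color class $I$ is piecewise syndetic \cite[Ch.~1]{Fu}: for some $h$, there are arbitrarily long intervals on which $I$ has gaps at most $h$.

Let $i,j\in I$ with $|i-j|\le h$. Then $u_iu_j^{-1}=\delta\zeta$, with $\delta\in\De$ and $\zeta\in Z$. The quantities $xy$ and $z$ of $u_iu_j^{-1}$ depend only on $i-j$. By Lemma \ref{flc}.a, $\zeta$ takes finitely many values modulo $\La_Z$. So there is a finite subgroup $Z_0$ of $Z$ such that all these $u_iu_j^{-1}$ lie in $\De Z_0$.

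Consequently, on each of our intervals, the $u_i$ with $i\in I$ lie in at most $|Z_0|$ cosets of $\De$. The same holds for the $v_i$ and $\De^-$. By van der Waerden's theorem, there are $b\in\m Z$ and $n\geq1$ such that
$$u_{b+in}u_{b+jn}^{-1}\in\De\quad\mbox{and}\quad v_{b+in}v_{b+jn}^{-1}\in\De^-\qquad\mbox{for }|i|,|j|\le d.$$
These elements are $\ell^bu_{ij}(t^n)\ell^{-b}$ and $\ell^bv_{ij}(t^n)\ell^{-b}$. Substitute $T=t^n$ in Lemma \ref{identity} and conjugate by $\ell^b$. We get $\ell^{rn}\in\Ga$. So $\Ga_L$ is infinite, which is the desired contradiction.

Together with Propositions \ref{caseI} and \ref{caseII}, this proves Theorem \ref{main}.

\end{document}
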